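\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Hull}{\operatorname{Hull}}

\begin{document}

\title{On infinite fibers and large laminations of Cannon--Thurston maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Cannon--Thurston map of a word-hyperbolic subgroup of a word-hyperbolic group need not be finite-to-one, and we determine which spaces occur as its fibers. Every non-elementary torsion-free word-hyperbolic group $H$ embeds in a word-hyperbolic group $G$ so that the Cannon--Thurston map $\partial H\to\partial G$ exists and every nonempty compact totally disconnected metrizable space is homeomorphic to one of its fibers. No other spaces are possible. The same fibers occur for a discrete free group of isometries of a real hyperbolic space without parabolics. We also show that Cannon--Thurston laminations satisfy no polynomial bound of Birman--Series type: their complexity can exceed $2^{n/\psi(n)}$ for any given computable nondecreasing unbounded function $\psi$.
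\end{abstract}

\maketitle

\section{Introduction}

Cannon and Thurston~\cite{CT} proved that if a closed hyperbolic $3$-manifold fibers over the circle, then the inclusion of the fiber group extends to a sphere-filling curve. This curve is close to being injective in two senses. First, it is finite-to-one. Second, the pairs of points that it identifies come from geodesic laminations on the fiber. By the work of Birman and Series~\cite{BS}, such laminations contain only polynomially many types of segments of length $n$, and so their sets of endpoints have Hausdorff dimension $0$.

Both properties make sense for a word-hyperbolic subgroup $H$ of a word-hyperbolic group $G$. A continuous extension $\partial i\colon\partial H\to\partial G$ of the inclusion is called the \emph{Cannon--Thurston map}. Its \emph{fibers} are the nonempty preimages of points. The \emph{Cannon--Thurston lamination} is
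\[
\Lambda=\{(p,q)\in\partial H\times\partial H: p\ne q,\ \partial i(p)=\partial i(q)\},
\]
and $\mathcal E_\Lambda\subseteq\partial H$ denotes the set of endpoints of its leaves. If $H$ is the free group $F_r$ with a fixed basis, the \emph{complexity} $p_\Lambda(n)$ is the number of reduced words of length $n$ that can be read along leaves of $\Lambda$. Mitra proved that $\partial i$ exists when $H$ is normal~\cite{M98a}, and when $H$ is a vertex group of a graph of hyperbolic groups with quasi-isometrically embedded edge groups~\cite{M98b}. Baker and Riley showed that it does not always exist~\cite{BR13}.

Swarup asked whether $\partial i$ is finite-to-one for such vertex groups \cite[Question~1.20]{Be}. Bounds on the fibers for various extensions of free groups were obtained by Kapovich and Lustig~\cite{KL}, by Dowdall, Kapovich and Taylor~\cite{DKT}, and by Ghosh~\cite{Gh}. Recently Bhattacharyya, Halder, Lazarovich and Mj~\cite{BHLM} proved that $\partial i$ is uniformly finite-to-one for all normal subgroups and all vertex groups as above. To our knowledge it has remained open whether the existence of $\partial i$ alone forces its fibers to be finite.

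The second property was studied by I.~Kapovich~\cite{Ka26}. He proved that $\mathcal E_\Lambda$ has Hausdorff dimension $0$ for $F_r\le F_r\rtimes_\phi\mathbb Z$ with $\phi$ atoroidal and fully irreducible, and he asked how large Cannon--Thurston laminations can be in general. Like that of Birman and Series, his argument starts from a polynomial bound on complexity.

We show that neither finiteness of fibers nor polynomial complexity survives in general. Our main result is the following (see Theorem~\ref{thm:fibers} and Corollary~\ref{cor:any} below).

\begin{thm}\label{thm:A}
Let $H$ be a non-elementary torsion-free word-hyperbolic group. Then $H$ embeds in a word-hyperbolic group $G$ so that the Cannon--Thurston map $\partial i\colon\partial H\to\partial G$ exists and every nonempty compact totally disconnected metrizable space is homeomorphic to a fiber of $\partial i$.
\end{thm}

Thus a single map has fibers of every finite cardinality, countable fibers of every countable Cantor--Bendixson rank, and Cantor sets as fibers. The theorem applies, for instance, to closed hyperbolic surface groups. In the basic example $H$ is free of rank $7$, and $G$ is a small cancellation group with $11$ generators and $30$ relators.

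For finitely generated Kleinian groups without parabolics acting on $\mathbb H^3$, the fibers are described by ending laminations~\cite{Mj17}. In higher dimensions they can be arbitrary (see Section~\ref{sec:klein}).

\begin{thm}\label{thm:B}
For some $d$ there is a finitely generated discrete free subgroup $H\le\operatorname{Isom}(\mathbb H^d)$ without parabolics whose orbit map extends continuously to a map $\partial H\to\partial\mathbb H^d$, such that every nonempty compact totally disconnected metrizable space is homeomorphic to a fiber of this map.
\end{thm}

Our last theorem concerns complexity (see Section~\ref{sec:growth}). A \emph{cylinder of length $n$} in $\partial F_r$ is the set of infinite reduced words with a given prefix of length $n$.

\begin{thm}\label{thm:C}
Let $r\ge2$ and let $\psi$ be a computable, nondecreasing, unbounded function from the positive integers to themselves. Then $F_r$ embeds in a word-hyperbolic group so that the Cannon--Thurston map exists and
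\[
p_\Lambda(n)\ge 2^{\,n/\psi(n)}\quad\text{for all large }n.
\]
Moreover, $\mathcal E_\Lambda$ carries a probability measure which, for all large $n$, gives mass at most $2^{-n/\psi(n)}$ to every cylinder of length $n$.
\end{thm}

\begin{rem}
These results are optimal. An easy argument (Proposition~\ref{prop:dim}) shows that $\mathcal E_\Lambda$ always has Hausdorff dimension $0$. Hence fibers are always totally disconnected. For $H=F_r$ it also follows, by \cite[Section~7]{Ka26}, that $p_\Lambda(n)=2^{o(n)}$. Since there are only countably many pairs $F_r\le G$, a diagonal argument shows that Theorem~\ref{thm:C} fails for some non-computable $\psi$.
\end{rem}

To prove Theorem~\ref{thm:A} we view the generators of $H$ as the moves of a nondeterministic machine. Each move erases the first letter of an infinite tape and may apply a substitution to the rest. A suitable tape defines a point of $\partial G$, and the fiber over this point turns out to be the space of all runs of the machine on that tape. The main work is to show that different runs create no relations in $H$ and that $\partial i$ exists. For this we build an explicit convex hull of $H$ and collapse it onto a tree. Theorem~\ref{thm:C} uses a counter program to make the limit sets of two free subgroups meet in a large set, while their free product still has a Cannon--Thurston map.

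Several ingredients are borrowed. Padding relations with small cancellation words goes back to Rips~\cite{Ri}. Subgroups generated by letters multiplied by stable letters come from the hyperbolic hydra of Brady, Dison and Riley~\cite{BDR}, for which Cannon--Thurston maps were constructed in~\cite{BR20}. The layered group in Section~\ref{sec:growth} is modelled on that of~\cite{BR13}. The passage from one free group to other groups follows \cite{Ka99,MO}. The passage to $\mathbb H^d$ follows Ray~\cite{Ray}, who combined a subdivision in the style of Wise~\cite{Wi} with a theorem of Desgroseilliers and Haglund~\cite{DH}.

\section{Cannon--Thurston maps and laminations}

\begin{conv}
Groups are identified with the vertex sets of their Cayley graphs, and ``hyperbolic'' means word-hyperbolic. We write $[x,y]_G$ for a geodesic in $G$, and $\Hull_G(Q)$ for the union of all geodesics with endpoints in $Q$. The word \emph{near} means within a distance bounded by a constant that depends only on the groups and generating sets involved. For an alphabet $X$, the set of finite positive words is $X^*$.
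\end{conv}

We use Mitra's criterion in the following form. Sufficiency is \cite[Lemma~2.1]{M98b}, and necessity is immediate from compactness.

\begin{lem}\label{lem:mitra}
Let $H\le G$ be hyperbolic groups. The Cannon--Thurston map exists if and only if for every finite $K\subseteq G$ there is a finite $K'\subseteq H$ such that, for all $h,h'\in H$, if $[h,h']_G$ meets $K$ then $[h,h']_H$ meets $K'$.
\end{lem}

The next statement is used only to show that our examples are optimal. See \cite{MiW} for a related statement about geodesic currents.

\begin{prop}\label{prop:dim}
If $H\le G$ are hyperbolic and the Cannon--Thurston map exists, then $\mathcal E_\Lambda$ has Hausdorff dimension $0$ in any visual metric on $\partial H$.
\end{prop}

\begin{proof}
Let $(q,p)\in\Lambda$ and let $(h_n)_{n\in\mathbb Z}$ be a geodesic in $H$ from $q$ to $p$. Put $d_n=d_G(h_0,h_n)$. We claim that $\liminf_{n\to+\infty}d_n/n=0$. Otherwise $d_n-\epsilon n\to\infty$ for some $\epsilon>0$, so there are infinitely many $n>0$ with $d_{n+j}\ge d_n+\epsilon j$ for all $j\ge0$. For such $n$, applying the hyperbolicity inequality in $G$ over dyadic blocks gives
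\[
(h_n,h_{2n})_{h_0}\ge\min_{j\ge0}\big[(h_{n+j},h_{n+j+1})_{h_0}-O(\log(j+2))\big]\ge d_n-O(1).
\]
So $h_n^{-1}[h_0,h_{2n}]_G$ meets a fixed ball. Along a subsequence, $h_n^{-1}(q,p)$ converges to a leaf $(q',p')\in\Lambda$, while $h_n^{-1}h_0\to q'$ and $h_n^{-1}h_{2n}\to p'$. Then $\partial i(q')\ne\partial i(p')$, a contradiction.

Hence, for every $\epsilon>0$, a ray from $1$ to a point of $\mathcal E_\Lambda$ contains infinitely many $h$ with $|h|_G\le\epsilon|h|_H$. There are at most $e^{C\epsilon n}$ such elements with $|h|_H=n$, where $C$ depends only on $G$. Their shadows have diameter $O(a^{-n})$, where $a$ is the visual parameter. So the dimension is at most $C\epsilon/\log a$.
\end{proof}

\section{Amalgamated products}\label{sec:amalgam}

Let $G=G'*_PG''$, where $G'$ and $G''$ are torsion-free hyperbolic groups and $P$ is malnormal and quasiconvex in $G'$. We allow $P$ to be distorted in $G''$. Then $G'$ is hyperbolic relative to $P$ \cite[Theorem~7.11]{Bo}, so $G$ is hyperbolic relative to $G''$ \cite[Theorem~0.1(2)]{Da}. Hence $G$ is torsion-free hyperbolic, and $G''$ is malnormal and quasiconvex in $G$; see~\cite{Os}. We generate $G$ by the union of finite generating sets of the factors.

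\begin{prop}\label{prop:amalgam}
Suppose that $P\le G''$ has a Cannon--Thurston map.
\begin{enumerate}
\item The inclusion $G'\le G$ has a Cannon--Thurston map. If it identifies two distinct points, then both lie in $g\,\partial P$ for some $g\in G'$.
\item Let $U\le G'$ and $B\le G''$ be finitely generated free subgroups with Cannon--Thurston maps, such that $U\cap P=B\cap P=1$. Suppose that each finite subset of $G''$ meets $b\Hull_{G''}(P)$ for only finitely many $b\in B$. Then $H=\langle U,B\rangle$ equals $U*B$, and $H\le G$ has a Cannon--Thurston map.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The relative Cayley graph of $(G',P)$ is isometrically embedded in that of $(G,G'')$, because a path that leaves $G'$ from a coset $gP$ must return through the same coset. So a relative geodesic $x=x_0,\dots,x_n=y$ of $G'$ is also one of $G$. The vertices of a relative geodesic lie near any ordinary geodesic with the same endpoints \cite[Lemma~8.8]{Hr}. Hence $[x,y]_G$ and $\bigcup_j[x_j,x_{j+1}]_G$ lie near each other, and the same holds in $G'$.

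Suppose that $[x,y]_G$ meets a finite set $K$. Then either some $x_j$ is near $K$, or some $[x_j,x_{j+1}]_G$ with endpoints in a coset $gP$ passes near $K$. In the second case $gG''$ passes near $K$, which leaves finitely many possibilities for $gP=gG''\cap G'$. By Lemma~\ref{lem:mitra} for $P\le G$, the geodesic of $gP$ from $x_j$ to $x_{j+1}$ meets a finite set depending only on $K$. This geodesic lies near $[x,y]_{G'}$. So in both cases $[x,y]_{G'}$ meets a finite set depending only on $K$, and the map exists.

Now let $x\to p$ and $y\to q$, where $p\ne q$ have the same image. Then $[x,y]_G$ leaves every finite set, and so do all the $x_j$, while $[x,y]_{G'}$ meets a fixed ball. Thus some $[x_j,x_{j+1}]_{G'}$ with endpoints in a coset $gP$ passes near this ball. Along a subsequence, $gP$ is constant and these endpoints converge to $p$ and $q$.

(2) Normal forms give $H=U*B$, $H\cap G'=U$ and $H\cap G''=B$. Let $h=h_0,\dots,h_n=h'$ be the endpoints of the syllables of a geodesic in $H$. The cosets $h_jG''$ lie on the geodesic from $hG''$ to $h'G''$ in the Bass--Serre tree, so $[h,h']_G$ meets all of them. If $h_j^{-1}h_{j+1}\in U$, then $h_jG''\ne h_{j+1}G''$. As $G''$ is malnormal and quasiconvex, the nearest-point projection of one of these cosets to the other has uniformly bounded diameter. Every geodesic from one coset to the other passes near this projection. So there is a point near both $[h,h']_G$ and $[h_j,h_{j+1}]_G$. Such a point exists for every second syllable, and thinness of quadrilaterals shows that $[h,h']_G$ lies near $\bigcup_j[h_j,h_{j+1}]_G$.

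Both $U\le G$ and $B\le G$ have Cannon--Thurston maps, the first by (1). By Lemma~\ref{lem:mitra} it now suffices to show that a finite set $K$ meets the hulls of only finitely many cosets $hB$ and $hU$ with $h\in H$. For $hB$ this holds because its hull lies near $hG''$.

If $\Hull_G(hU)$ meets $K$, then by the proof of (1) some $\Hull_G(hgP)$ with $g\in G'$ passes near $K$. There are finitely many possibilities for the vertex $v=hgG''$, and we fix one. Let $\mathcal T$ be the subtree of the Bass--Serre tree formed by the $H$-translates of the edge $P$. If $v\notin\mathcal T$, then $hG'$ is the only neighbor of $v$ in $\mathcal T$, so $hU$ is determined. If $v\in\mathcal T$, then the edge $hgP$ lies in $\mathcal T$. After translating by an element of $H$ we have $v=G''$ and $hgP=bP$ with $b\in B$. The hypothesis leaves finitely many possibilities for $b$, and $hU=bU$.
\end{proof}

\begin{cor}\label{cor:transfer}
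Let $F$ be a finitely generated free subgroup of a torsion-free hyperbolic group $G$, with a Cannon--Thurston map. Let $H$ be a non-elementary torsion-free hyperbolic group. Then there are a quasiconvex embedding $F\le H$ and a hyperbolic group $\widetilde G\ge H$ such that the Cannon--Thurston map $\partial H\to\partial\widetilde G$ exists and every fiber of $\partial F\to\partial G$ is one of its fibers.
\end{cor}

\begin{proof}
By \cite[Theorem~C]{Ka99}, $H$ contains a malnormal quasiconvex copy of $F_2$, which in turn contains a malnormal copy of $F$. Put $\widetilde G=H*_FG$ and apply Proposition~\ref{prop:amalgam}(1). Note that $\partial G$ embeds in $\partial\widetilde G$, and that distinct cosets of $F$ have disjoint limit sets in $\partial H$.
\end{proof}

\section{Transducer groups}\label{sec:trans}

\subsection{Presentations}

\begin{defn}[Transducer group]
Fix finite alphabets $X=D\sqcup M$ and $S$, with $|D|\ge2$. The elements of $D$, $M$ and $S$ are called \emph{noise letters}, \emph{signals} and \emph{stable letters}. Suppose that each $x\in X$ acts on $S$ by a permutation $s\mapsto s^x$, and that a possibly empty word $\beta(s,x)\in M^*$ is given for all $s\in S$ and $x\in X$. Take $\ell\ge3000$ with $|\beta(s,x)|\le\ell/1000$ for all $s,x$. Choose \emph{blocks}
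\[
\phi(s,x)=\kappa(s,x)\,\beta(s,x)\,\kappa'(s,x),\qquad\kappa(s,x),\ \kappa'(s,x)\in D^*,
\]
of length $\ell$ with $|\kappa(s,x)|=\lfloor\ell/2\rfloor$, so that no word of length $\lfloor\ell/1000\rfloor$ occurs twice in the collection of words $\kappa(s,x)\kappa'(s,x)$. For large $\ell$ this can be done by cutting up a de Bruijn word. The associated \emph{transducer group} is
\[
G=\langle X,S\mid s^{-1}x\,s^x=\phi(s,x)\ \text{ for } s\in S,\ x\in X\rangle .
\]
\end{defn}

Pieces have length less than $\ell/100$, so $G$ is a torsion-free hyperbolic $C'(1/100)$ group. We extend the notation to $w,w'\in F(X)$ and $\tau\in S^*$ by putting $\phi(\emptyset,w)=w$ and
\begin{gather*}
\phi(s,ww')=\phi(s,w)\phi(s^w,w'),\\
\phi(s\tau,w)=\phi(\tau,\phi(s,w)),\qquad(s\tau)^w=s^w\tau^{\phi(s,w)} .
\end{gather*}
Then $w\,\tau^w=\tau\,\phi(\tau,w)$ in $G$. The bound on pieces gives:
\begin{itemize}
\item[$(\dag)$] If $w$ is reduced, then free reduction of $\phi(s,w)$ removes fewer than $\ell/100$ letters from each end of each block.
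\end{itemize}
The action on $S$ defines a finite cover of the rose on $X$, and by $(\dag)$ the map $\phi$ is $\pi_1$-injective on each component of this cover. So $G$ is a multiple HNN extension of $F(X)$ along finitely generated subgroups. By~\cite{M98b}, the inclusion $F(X)\le G$ has a Cannon--Thurston map.

A reduced word, or a path labelled by it, is \emph{taut} if no subword is more than $9/10$ of a cyclic permutation of a relator or its inverse. It is \emph{bare} if it has no noise letters. Geodesics and bare paths are taut.

\begin{lem}\label{lem:taut}
The following hold in the Cayley graph of $G$.
\begin{enumerate}
\item Two taut paths with the same endpoints lie near each other. If one of them is bare, they are equal. In particular, bare paths are geodesics, and nonempty taut words are nontrivial in $G$.
\item For every $R$ there is $R'$ such that a taut path $p$ passing within $R$ of both endpoints of a bare path $q$ contains all edges of $q$, except possibly the first and last $R'$.
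\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Theorem~9.4]{MW}, a reduced disc diagram is a point, a single cell or a ladder, or else it has at least three spurs or shells. Here a shell is a cell whose boundary consists of at most three pieces and a subpath of the boundary of the diagram. In a diagram between two taut paths, each spur or shell must contain one of the two common endpoints in the interior of its outer path. So every cell of the diagram is bounded by a subpath of each of the two paths and at most two pieces. Neither subpath is bare, since the other would then be more than $9/10$ of a relator. This proves (1).

For (2), pass to a subpath of $p$ whose endpoints $x,y$ are within $R$ of those of $q$. Let $x',y'$ be closest points of $q$ to $x,y$. If $q$ is long, then the path that follows $[x,x']$, then $q$, then $[y',y]$ is taut. By the above, an edge of $q$ between $x'$ and $y'$ and more than $\ell+3$ from both lies in no cell of the diagram between this path and $p$. So it lies on $p$.
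\end{proof}

\subsection{Saturated graphs}

Consider a connected graph whose edges are oriented and labelled by $X\sqcup S$. It is \emph{folded} if no two edges with the same label have the same origin or the same terminus. Edges labelled by $X$ are \emph{horizontal}. Edges labelled by $S$ are \emph{vertical}, and we picture them pointing down. A \emph{cell} is a closed path labelled by a relator. It has a \emph{top} $x$, a \emph{left side} $s$, a \emph{right side} $s^x$ and a \emph{bottom} $\phi(s,x)$. We attach a disc along each cell.

\begin{defn}[Saturated graph]
A folded graph is \emph{saturated} if:
\begin{itemize}
\item[(S1)] every vertex has an incoming and an outgoing $d$-edge for each $d\in D$;
\item[(S2)] every path labelled $s^{-1}xs^x$ is part of a cell;
\item[(S3)] every path labelled $\phi(s,x)$ is the bottom of a cell.
\end{itemize}
It is \emph{presaturated} if (S1) and (S2) hold, and (S3) holds for those paths whose origin has an incoming $s$-edge or whose terminus has an incoming $s^x$-edge.
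\end{defn}

A presaturated graph can be enlarged by a \emph{layer} as follows. For each vertex $v$ without an incoming $s$-edge, add a vertex $(v,s)$ and an $s$-edge from it to $v$. For each path from $v$ to $v'$ labelled $\phi(s,x)$ that is not a bottom, add an $x$-edge from $(v,s)$ to $(v',s^x)$. This creates exactly one cell. Finally attach trees of noise edges at the new vertices to restore (S1).

The result is folded, because $x$ permutes $S$, and it satisfies (S2). All old horizontal paths now satisfy (S3), and the new vertices have no incoming vertical edges. So the result is again presaturated. Adding infinitely many layers gives a saturated graph, the \emph{saturation}.

The next lemma is the familiar fact that a complex with no missing shells is quasiconvex.

\begin{lem}\label{lem:sat}
The universal cover $Y$ of a saturated complex $\overline Y$ embeds in the Cayley complex of $G$, and any two vertices of $Y$ are joined by a taut path in $Y$. In particular, $\pi_1\overline Y$ embeds in $G$. If $Y$ contains a subpath of length at least $4\ell/5$ of the bottom of a cell, then it contains the cell.
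\end{lem}

\begin{proof}
A subpath of a bottom of length at least $4\ell/5$ contains the central part $\beta(s,x)$. A path that is more than $9/10$ of a relator contains either this central part or $s^{-1}xs^x$. In all cases the path extends to a cell, by (S1) and (S3) or by (S2). Hence shortest paths in $Y$ are taut, and Lemma~\ref{lem:taut}(1) applies.
\end{proof}

\subsection{Positive paths}

Let $Y$ be as in Lemma~\ref{lem:sat}. The top of a cell of $Y$ is \emph{directly above} each edge of its bottom. The reflexive transitive closure of this relation is called \emph{above}.

\begin{lem}\label{lem:positive}
Let $\sigma$ be a nontrivial path in $Y$ with label in $X^*$. Then its endpoints are joined by a taut path $\hat\sigma$ in $Y$ that lies near the set of edges above edges of $\sigma$. Moreover, every signal edge of $\hat\sigma$ is above an edge of $\sigma$.
\end{lem}

\begin{proof}
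Choose edge-disjoint subpaths $\mu_1,\dots,\mu_k$ of $\sigma$ of maximal total length, each labelled by a subword of a block of length at least $4\ell/5$. Each $\mu_j$ lies in the bottom $u_j\mu_jv_j$ of a cell of $Y$, where $u_j,v_j$ are noise paths of length at most $\ell/5$. Replace $\mu_j$ by the rest of the boundary of this cell, which has the form $u_j^{-1}s_j^{-1}x_js_j'v_j^{-1}$. Remove all backtracks $s_j's_{j+1}^{-1}$. By maximality there are no other backtracks. The tops $x_j$ now form positive paths shorter than $\sigma$. Treat each of these recursively, and call the result $\hat\sigma$.

Every positively traversed horizontal edge of $\hat\sigma$ is above an edge of $\sigma$. Every other edge is a noise edge or a vertical edge, and it lies in a cell whose top is above an edge of $\sigma$. It remains to check that the reduced path $\hat\sigma$ is taut. Its positive horizontal subpaths contain no subword of a block of length at least $4\ell/5$. Its negative horizontal subpaths have length at most $2\ell/5$. So a subpath that is more than $9/10$ of a relator must contain $(s^{-1}xs^x)^{\pm1}$. By construction, a horizontal segment that lies between an upward edge and a downward edge, in this order, is positive. So the exponent is $+1$, and the rest of the subpath consists of two negative segments. Its length is then at most $4\ell/5+3$, a contradiction.
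\end{proof}

\section{A subgroup with arbitrary fibers}\label{sec:main}

\subsection{The groups}

Let $D$ be any finite set with $|D|\ge2$. Put
\[
A=\{a_0,a_1,m\},\qquad M=A\cup\{c\},\qquad S=\{s_a:a\in A\}\cup\{t_0,t_1\}.
\]
The letter $m$ interchanges $t_0$ and $t_1$ and fixes each $s_a$. All other letters of $X=D\sqcup M$ act trivially. Fix an injective map $\nu\colon X\to\{a_0,a_1\}^k$, where $k=\lceil\log_2|X|\rceil$, and put
\[
\beta(s_a,x)=\begin{cases}x&x\in M,\\ \emptyset&x\in D,\end{cases}
\qquad
\beta(t_i,x)=\begin{cases}x\,\nu(x)&i=1\text{ and }x\in\{m,c\},\\ \nu(x)&\text{otherwise.}\end{cases}
\]
Let $G$ be an associated transducer group. Put $\bar s_a=a$ and $\bar t_0=\bar t_1=c$. For $s\in S$ put $y_s=\bar s\,s$, and let
\[
H=\langle D,\ y_s\ (s\in S)\rangle=\langle D,\ a_0s_{a_0},\ a_1s_{a_1},\ ms_m,\ ct_0,\ ct_1\rangle .
\]

\begin{thm}\label{thm:fibers}
The group $H$ is free on these generators, the Cannon--Thurston map $\partial i\colon\partial H\to\partial G$ exists, and every nonempty compact totally disconnected metrizable space is homeomorphic to a fiber of $\partial i$.
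\end{thm}

The two generators that begin with $c$ will produce the branching. The code $\nu$ turns noise into signals, and this prevents relations between the branches. The letter $m$ drives a binary adding machine that selects which branch splits next.

\subsection{A convex hull}

Define a horizontal graph $\Gamma$ as follows. Its \emph{positive vertices} are the words in $A^*\sqcup A^*cX^*$, and its base vertex $o$ is the empty word. There is an $x$-edge from $w$ to $wx$ whenever both are positive vertices, and there is a $d$-loop at $w$ for all $w\in A^*$ and $d\in D$. Finally, attach trees of noise edges at the vertices of $A^*cX^*$ to achieve (S1). The new vertices are naturally named by reduced words $wu$, with $w\in A^*cX^*$ and $u\in F(D)$, that contain a negative letter. They meet no signal edges.

The graph $\Gamma$ is folded, and every positive word can be read from every positive vertex. If a word $w$ can be read from $o$, let $[w]$ be the vertex where it ends. Its name is obtained by reducing $w$ and deleting all noise letters that are not preceded by some $c$.

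Let $\Gamma_{s_a}$ be the full subgraph on the vertices beginning with $a$, and let $\Gamma_{t_0}=\Gamma_{t_1}$ be the full subgraph on $cX^*$. For each $s\in S$ and each vertex $\bar sw$ of $\Gamma_s$, add a vertical edge
\begin{equation}\label{eq:vertical}
\bar s\,w\ \xrightarrow{\ \ s^w\ \ }\ [\phi(s,w)] .
\end{equation}
The target is defined because $\phi(s,w)$ is a positive word followed by a noise word. Call the resulting graph $\overline Y_0$.

\begin{lem}
The graph $\overline Y_0$ is presaturated.
\end{lem}

\begin{proof}
\emph{Foldedness.} Each vertex of $\Gamma_s$ has exactly one outgoing $s$-edge. We check that the label and terminus of \eqref{eq:vertical} determine $w$. Let $s=s_a$. If $w\in A^*$, the terminus is $w$. If $w=w_1cw_2$ with $w_1\in A^*$, the terminus is $w_1c\,\kappa'(s,c)\phi(s,w_2)$, and $\phi(s,\cdot)$ is injective by $(\dag)$. Now let $s=t_i$. The signals of the terminus spell the product of the words $\beta$ attached to the letters of $w$. If $w=w'x$, the last $k$ signals spell $\nu(x)$. They determine $x$, hence $s^{w'}$ (as $s^w$ is known), and hence $\beta(s^{w'},x)$. Removing this suffix and repeating recovers $w$.

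\emph{(S2).} The middle edge of a path labelled $s^{-1}xs^x$ lies in $\Gamma_s$. Unless it is a loop, the cell exists by the product rule for $\phi$. If it is a noise loop at $aw\in A^*$, the noise word $\phi(s_a,x)$ labels a closed path at $w$.

\emph{The weak form of (S3).} Consider an edge \eqref{eq:vertical}. Suppose that a block with top letter $x$ and left side $s^w$ can be read forward from $[\phi(s,w)]$, or that one with right side $s^w$ can be read backward from it. By (S2) it suffices to show that $x$, respectively $x^{-1}$, can be read from $\bar sw$ inside $\Gamma_s$.

Let $s=t_i$. The forward case is clear. In the backward case the signals of $[\phi(s,w)]$ end with $\nu(x)$, so $w$ ends with $x$, as required.

Let $s=s_a$. If $x\in D$, use (S1). Let $x\in M$. In the forward case $[\phi(s,w)\kappa(s,x)]$ meets a signal edge, so it is a positive vertex. By $(\dag)$ the word $w$ is positive, so $x$ can be read from $aw$. In the backward case $[\phi(s,w)\kappa'(s,x)^{-1}]$ is a positive vertex ending with $x$. If $w\in A^*$, this vertex is $w$. If $w$ contains $c$, then $(\dag)$ shows that $wx^{-1}$ is not reduced. In both cases $w$ ends with $x$.
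\end{proof}

Let $\overline Y$ be the saturation of $\overline Y_0$. We regard its universal cover $Y$ as a subcomplex of the Cayley complex, with $1$ lying over $o$. Let $\overline T\subseteq\overline Y$ be the finite graph formed by the noise loops at $o$, the four signal edges at $o$, and the five vertical edges from $\bar s$ to $o$. The generators of $H$ label a free basis of $\pi_1\overline T$.

The \emph{rank} of a vertex of $\Gamma$ is the triple consisting of its number of letters $c$, its number of letters from $A$, and its length. Ranks are well-ordered lexicographically. The pair formed by the first two coordinates decreases strictly along vertical edges. It does not decrease along horizontal edges, and it is constant along noise edges. Hence:
\begin{itemize}
\item[$(\ddag)$] In a cell of $\overline Y_0$, all vertices of the bottom have smaller rank than the terminus of the top. If the top is a noise edge, they also have smaller rank than its origin.
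\end{itemize}

We now rebuild $\overline Y_0$ from $\overline T$, treating the vertices $v\ne o$ in order of rank. Let $v^-$ be $v$ with its last letter deleted.
\begin{enumerate}
\item[(a)] Let $v\in\Gamma_{s_a}$. If $v\ne a$, add $v$ together with its outgoing vertical edge, and then add the edge between $v^-$ and $v$ together with the cell below it. If $v\in A^*$, also add each noise loop at $v$ together with the cell below it.
\item[(b)] Let $v=cw$ with $\emptyset\ne w\in X^*$. Add $v$ together with its outgoing $t_0^w$-edge. Then add the edge from $v^-$ to $v$ together with the cell whose right side is that vertical edge. Finally add the outgoing $t_1^w$-edge together with the other cell with the same top. We call this last edge \emph{secondary}.
\item[(c)] If $v$ begins with $c$ and is not positive, add $v$ together with the edge joining it to $v^-$.
\end{enumerate}
The layers of the saturation are then added in the same way, each new cell together with its top. By $(\ddag)$, every step either adds a vertex with one edge, or adds a cell with one edge of its boundary, the other edges being already present. In the second case we call the new edge the \emph{free edge} of the cell. Every free edge is a top or a secondary edge.

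These steps are homotopy equivalences, so $\pi_1\overline T\to\pi_1\overline Y$ is an isomorphism. By Lemma~\ref{lem:sat}, \emph{$H$ is free on the given generators}. The preimage $T\subseteq Y$ of $\overline T$ is a tree, and collapsing its signal edges gives the Cayley tree of $H$.

Reversing the steps defines a retraction $\rho$ of the $1$-skeleton of $Y$ onto $T$. It collapses each edge that was added with a vertex. It sends a free edge to the image of the rest of the boundary of its cell. By induction along the construction, each edge is sent to a finite edge-path.

\subsection{Existence of the Cannon--Thurston map}

For horizontal edges $e,e'$ of $Y$, write $e\to e'$ if $e'$ is directly above $e$, or if $ee'$ is a positive path that projects into $\Gamma_{t_0}$. For an edge $\epsilon$ of $T$, let $W(\epsilon)$ be the set of edges that can be reached by a possibly empty chain of arrows from a horizontal edge sharing a vertex with $\epsilon$.

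\begin{lem}\label{lem:finite}
Each edge of $Y$ belongs to $W(\epsilon)$ for only finitely many $\epsilon$.
\end{lem}

\begin{proof}
Finitely many arrows end at each edge. Following an arrow backward either lowers the layer or, over $\overline Y_0$, lowers the rank of the terminus. By K\"onig's lemma, each edge is reached from only finitely many edges.
\end{proof}

\begin{lem}\label{lem:track}
Suppose that $\rho(f)$ traverses $\epsilon$. Then there are edges $e_1,\dots,e_j\in W(\epsilon)$, each directly above the previous one, and a positive path $\sigma\subseteq W(\epsilon)$ beginning with $e_j$, such that $e_1$ meets $\epsilon$ and the last edge of $\sigma$ meets $f$. Consequently every geodesic from $\epsilon$ to $f$ lies near $W(\epsilon)$.
\end{lem}

\begin{proof}
If $f=\epsilon$, take any horizontal edge meeting it. Otherwise there is a sequence $\epsilon=f_0,f_1,\dots,f_n=f$ in which $f_i$ is the free edge of a cell $C_i$ that has $f_{i-1}$ among its other edges. A secondary edge lies in its own cell, and otherwise only in cells where it is the left side and the free edge is the right side. So in $f_1,\dots,f_n$ the tops come first and the secondary edges last.

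Let $i\ge2$. If $f_{i-1}$ is a top, then the top of $C_i$ equals it or is directly above it. If $f_{i-1}$ is secondary, then the tops of $C_{i-1}$ and $C_i$ form a positive path over $\Gamma_{t_0}$. Finally, no edge of $T$ is a top, so $\epsilon$ is a side of $C_1$ or lies in its bottom. The tops of the cells $C_i$, preceded by $\epsilon$ in the latter case, give $e_1,\dots,e_j$ and $\sigma$.

Let $\lambda\colon G\to\mathbb Z$ send $X$ to $0$ and $S$ to $-1$. It increases by $1$ at each step of $e_1,\dots,e_j$, so this chain is a quasigeodesic with uniform constants. The path $\hat\sigma$ is taut and lies near $W(\epsilon)$, by Lemma~\ref{lem:positive}. The last assertion follows from thinness of triangles.
\end{proof}

\begin{prop}
The Cannon--Thurston map $\partial i\colon\partial H\to\partial G$ exists.
\end{prop}

\begin{proof}
Let $K\subseteq G$ be finite, and suppose that $[h,h']_G$ meets $K$, where $h,h'\in H$. Join $h$ to $h'$ by a taut path $p$ in $Y$. It has a vertex $z$ near $K$. If $\rho(z)\notin[h,h']_T$, let $\epsilon$ be the last edge of the shortest arc in $T$ from $\rho(z)$ to $[h,h']_T$. This edge separates $\rho(z)$ from both $h$ and $h'$. So $p$ has edges $f$ and $f'$, one on each side of $z$, whose images under $\rho$ traverse $\epsilon$.

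The vertex $z$ is near a geodesic from $f$ to $f'$, and hence near a geodesic from $\epsilon$ to $f$ or to $f'$. By Lemma~\ref{lem:track}, $W(\epsilon)$ passes near $K$. By Lemma~\ref{lem:finite}, there are only finitely many such $\epsilon$. So in all cases $[h,h']_T$ meets a finite set depending only on $K$, and Lemma~\ref{lem:mitra} applies.
\end{proof}

\subsection{Runs and fibers}

A \emph{tape} is a finite or infinite positive word in $X$. The generators of $H$ act on tapes by the partially defined \emph{moves}
\[
d\colon\ dw\mapsto w\quad(d\in D),\qquad y_s\colon\ \bar sw\mapsto\phi(s,w)\quad(s\in S).
\]
A \emph{run} on a tape $w$ is a positive word in the generators of $H$ whose letters can be applied to $w$ in turn. The tape left by a finite run $h$ is denoted by $w_h$. The run is \emph{complete} if $w_h$ is empty.

Let $w$ be finite. A move $d$ shortens $w$ without changing $[w]$, and a move $y_s$ takes $[w]$ along a vertical edge. Since ranks decrease, $w$ has finitely many runs, and each extends to a complete one. Let $\tau(h)\in S^*$ be the label of the vertical path followed by a run $h$. The relation $\bar sw's^{w'}=y_s\phi(s,w')$ gives, by induction,
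\begin{equation}\label{eq:run}
w\,\tau(h)=h\,w_h\quad\text{in }G.
\end{equation}
A complete run $h$ on $w$ with $\tau(h)=\tau$ is also a run on any longer finite tape $ww'$. There it leaves $\phi(\tau,w')$ and follows the vertical word $\tau^{w'}$.

Fix an infinite tape $\omega$ in the letters $m$ and $c$. It labels a bare ray in $Y$ from $1$ to a point $\xi_\omega\in\partial G$. Let $\omega(n)$ be its prefix of length $n$, and let $R_n$ be the finite set of complete runs on $\omega(n)$. The set $\mathcal R(\omega)\subseteq\partial H$ of infinite runs on $\omega$ is homeomorphic to $\varprojlim R_n$, where the bonding maps take prefixes.

\begin{prop}\label{prop:fiber}
We have $(\partial i)^{-1}(\xi_\omega)=\mathcal R(\omega)$.
\end{prop}

\begin{proof}
By \eqref{eq:run}, an element $h\in R_n$ is represented by the bare word $\omega(n)\tau(h)$. So every infinite run converges to $\xi=\xi_\omega$.

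For the converse, let $\Theta\subseteq Y$ be the union, over all finite runs $h$ on $\omega$, of the rays that start at $h$ and are labelled $\omega_h$. A vertex of such a ray that does not lie over $o$ has the form $hu\bar sw$ with $u\in D^*$. Its outgoing $s^w$-edge ends at $huy_s\phi(s,w)$, which is on the ray of the run $huy_s$. So $\Theta$ is closed under descending along vertical edges of $Y$. In the same way, if $\Theta$ contains the top of a cell of $Y$, then it contains the bottom. Also, each vertex of $\Gamma_{t_0}$ has only one incoming horizontal edge from a positive vertex. It follows that $e\to e'$ and $e'\subseteq\Theta$ imply $e\subseteq\Theta$. The vertices of $\Theta$ over $o$ are runs, so every vertex of $\Theta\cap T$ is within distance $1$ of a run in $T$.

Let $p\in\partial H\setminus\mathcal R(\omega)$. Choose an edge $\epsilon$ of $T$ that separates $p$ from all finite runs and has distance more than $1$ from them. Then $\epsilon$ does not meet $\Theta$, so \emph{$W(\epsilon)$ contains no edge of the ray $\omega$}.

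Suppose that $\partial i(p)=\xi$. Let $g_n\in H$ tend to $p$, and join $1$ to $g_n$ by a taut path in $Y$. Since $g_n\to\xi$, Lemma~\ref{lem:taut} shows that this path passes through a vertex $z_n$ of the ray $\omega$ with $z_n\to\xi$. The point $\rho(z_n)$ is reached from $z_n$ along vertical edges, so it lies in $\Theta\cap T$. For large $n$ it is therefore separated from $g_n$ by $\epsilon$. So the path has an edge $f_n$ after $z_n$ such that $\rho(f_n)$ traverses $\epsilon$. Note that $f_n\to\xi$.

Apply Lemma~\ref{lem:track} to $f_n$. We obtain a chain from $\epsilon$ to the origin $x_n$ of a positive path $\sigma_n$. The homomorphism $\lambda$ grows linearly along these uniformly quasigeodesic chains and vanishes on the ray $\omega$. So the Gromov products $(x_n,\xi)_1$ are bounded. Since $f_n\to\xi$, the taut paths $\hat\sigma_n$ pass near both endpoints of arbitrarily long segments of the ray $\omega$. By Lemma~\ref{lem:taut}(2), some $\hat\sigma_n$ contains an edge of this ray. It is a signal edge, so by Lemma~\ref{lem:positive} it is above an edge of $\sigma_n$. Hence it belongs to $W(\epsilon)$, a contradiction.
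\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibers}]
It remains to realize a given space $Z$ as $\mathcal R(\omega)$. The \emph{address} of $\tau\in S^*$ is the binary word formed by the subscripts of its letters $t_0,t_1$, from left to right. The address of $h\in R_n$ is that of $\tau(h)$. Call an address \emph{full} if it contains no $0$.

Let $x\in\{m,c\}$. By the definition of $\beta$, the word $\phi(\tau,x)$ contains exactly one letter from $\{m,c\}$, namely $x$, if the address of $\tau$ is full. Otherwise it contains none. We have $\tau^c=\tau$. The address of $\tau^m$ is obtained from that of $\tau$ by adding $1$ in binary, with the least significant digit first and overflow discarded.

A finite tape without $c$ has a unique complete run, and this run uses no letter $t_i$. A finite tape with one $c$ and no $m$ has exactly two complete runs, with addresses $0$ and $1$. So $R_{n+1}$ is obtained from $R_n$ as follows.
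\begin{itemize}
\item If the next letter of $\omega$ is $m$, every run extends uniquely, and $1$ is added to its address.
\item If it is $c$, a run with full address $\alpha$ has two extensions, with addresses $\alpha0$ and $\alpha1$. Every other run extends uniquely and keeps its address.
\end{itemize}
Adding $1$ is an automorphism of the rooted binary tree that is transitive on each level. By induction, the address of a run in $R_n$ is never a prefix of the address of another. In particular at most one run has a full address. Given any $h\in R_n$, appending a suitable power of $m$ makes its address full. Appending $c$ then splits this run in two, and splits no other.

Choose clopen partitions $\{Z\}=\mathcal P_0,\mathcal P_1,\dots$ that together separate the points of $Z$, each obtained from the previous one by splitting one member into two nonempty parts. The sequence terminates if $Z$ is finite. Choose $\omega=m^{k_1}c\,m^{k_2}c\cdots$ so as to perform the same splittings, ending with $m^\infty$ if $Z$ is finite. Then $\mathcal R(\omega)\cong\varprojlim\mathcal P_j\cong Z$, and Proposition~\ref{prop:fiber} completes the proof.
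\end{proof}

Together with Corollary~\ref{cor:transfer} this gives:

\begin{cor}\label{cor:any}
Theorem~\ref{thm:A} holds.
\end{cor}

\subsection{Kleinian groups}\label{sec:klein}

We use the following case of \cite[Theorem~1.7]{DH}. If a group acts faithfully, properly and cocompactly on a simply connected polygonal complex whose faces are octagons and whose vertex links have girth at least $4$, then it has a faithful convex cocompact representation in some $\operatorname{Isom}(\mathbb H^d)$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
In Theorem~\ref{thm:fibers} take $|D|=q$ large, and let $\ell$ be the least integer with $\ell\ge1000(k+1)$ and $\ell+3\equiv2\pmod6$. The total length of the blocks is $O(q\log q)$, which is less than $q^2$. So we may choose the words $\kappa\kappa'$ with no repeated two-letter subword.

Call a corner of a relator polygon \emph{special} if one of its two sides is not labelled by noise. The special corners form at most two arcs of at most $k+2$ corners each, and each arc is followed by at least $\ell/3$ noise sides. Go through each arc from its last corner to its first. At each corner, cut off an octagon by the diagonal that spans the next seven sides of the remaining polygon. These cuts do not reach the other arc, since $7(k+2)<\ell/3$. The number of sides stays congruent to $2$ modulo $6$, so the rest can also be cut into octagons by diagonals.

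This subdivides the link of the presentation complex so that each special corner has length at least $2$. The original link has no loops. Its non-special edges join incoming noise germs to outgoing noise germs, and none of them is parallel to another edge. So every cycle of length $2$ consists of special edges, and every cycle of length $3$ contains one. The subdivided link therefore has girth at least $4$.

Thus $G$ is convex cocompact in some $\operatorname{Isom}(\mathbb H^d)$. Its orbit map extends to an embedding $\partial G\to\partial\mathbb H^d$, so the subgroup $H$ has the required properties.
\end{proof}

\section{Laminations of almost exponential growth}\label{sec:growth}

In this section we prove Theorem~\ref{thm:C}. The notation of Section~\ref{sec:main} is no longer in force. Choose an increasing computable function $N$ with $N(k-1)\ge k!$ and $\psi(N(k-1))\ge k!$ for all $k\ge1$.

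\subsection{A counter program}

A \emph{program} consists of a finite set $I$ of counters, a finite set $J$ of instructions, a subset of initial instructions, and a relation saying which instruction may follow which. Each instruction increments a counter, decrements it, tests that it is zero, or does nothing. A \emph{computation} is a finite or infinite sequence of instructions that starts with an initial one and respects the relation, such that, starting with all counters at zero, no counter becomes negative and all tests succeed.

Deterministic programs of this kind compute all computable functions~\cite{Mi}. So there is a program, with a distinguished instruction $\star$, whose computations are the prefixes of a single infinite sequence
\begin{equation}\label{eq:comp}
u_0\star u_1\star u_2\star\cdots,\qquad\text{where $\star$ does not occur in $u_k$ and }|u_k|\ge N(k).
\end{equation}

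We modify it twice. First, give each counter a \emph{capacity}, initially $1$, and allow an instruction to \emph{enlarge} a counter whose value is zero, which doubles its capacity. Add an auxiliary counter. Replace each increment of an original counter $i$ by the following routine: enlarge the auxiliary counter, move the contents of $i$ to it, enlarge $i$, move the contents back, and increment $i$. Since $n<2^n$, every value now stays below the corresponding capacity. Second, replace every instruction other than $\star$ by two interchangeable copies.

The infinite computations now have the form \eqref{eq:comp}, with fixed lengths $|u_k|\ge N(k)$ and a free binary choice at every letter of every $u_k$. The finite computations are their prefixes. Only finitely many computations contain $\star$ a given number of times.

\subsection{Three groups}

Let $G_1$ be a transducer group with noise alphabet $D_1$, signals $m_i^+,m_i^-,z_i,f_j,e$, and stable letters $t_{i,0},t_{i,1},s_j$, where $i\in I$ and $j\in J$. The letters $m_i^\pm$ interchange $t_{i,0}$ and $t_{i,1}$, and there is no other action. The word $\beta(s,x)$ is empty for a noise letter $x$ and equals $x$ for a signal $x$, with these exceptions:
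\begin{gather*}
\beta(t_{i,0},m_i^+)=\beta(t_{i,1},m_i^-)=\emptyset,\qquad\beta(t_{i,1},z_i)=e,\\
\beta(s_j,f_{j'})=\emptyset\ \text{ if $j'$ may follow $j$},\qquad\beta(s_j,f_{j'})=e\ \text{ otherwise.}
\end{gather*}
Let $X_0$ consist of $D_1$, all $z_i$, and those $f_j$ with $j$ initial. Put $P=F(X_0)$.

Let $\overline Y$ be the saturation of the rose on $X_0$, and let $Y\supseteq P$ be its universal cover. The vertices of $\overline Y$ are the positive words $\tau$ in the stable letters. There is an $s$-edge from $s\tau$ to $\tau$, and there is an $x$-edge from $\tau$ to $\tau^x$ exactly when $\phi(\tau,x)\in X_0^*$.

Read the letters $t_{i,0},t_{i,1}$ of $\tau$ as the binary digits of counter $i$, least significant first. If there are $n$ of them, the capacity is $2^n$. Then $m_i^\pm$ can be read from $\tau$ exactly when adding $\pm1$ leaves the value nonnegative and below the capacity, and reading it performs this addition. The letter $z_i$ can be read exactly when the value is zero. Reading $t_{i,0}^{-1}$ enlarges a zero counter. Finally, $f_{j'}$ can be read from $s_j\tau$ exactly when $j'$ may follow $j$, and from the empty word exactly when $j'$ is initial.

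For $j\in J$ put $g_j=f_j\,o_j\,s_j^{-1}$, where $o_j$ is $m_i^+$, $m_i^-$, $z_i$, $t_{i,0}^{-1}$ or empty, according to the operation of $j$. We identify computations with positive words in the $g_j$. Every reduced word in the $g_j$ is bare as written, and $g_j^{-1}$ can be read only from vertices that begin with $s_j$. By induction on length:
\begin{itemize}
\item[$(*)$] A reduced word in the $g_j$ labels a path from $1$ in $Y$ if and only if it is a computation.
\end{itemize}

Put $C=\langle g_j:j\in J\rangle$. Killing all generators except the $s_j$ maps $C$ isomorphically onto the free group on the $s_j$. So $C$ is a free retract of $G_1$, and $C\cap P=1$. A retract of a torsion-free hyperbolic group is undistorted, hence quasiconvex. It is also malnormal. Indeed, if $\pi$ is the retraction and $g$ conjugates $1\ne x\in C$ into $C$, then $\pi(g)^{-1}g$ lies both in $\ker\pi$ and in the cyclic centralizer of $x$, so it is trivial.

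Let $G_2$ be a transducer group with a new noise alphabet, signals $g_j$ for $j\ne\star$, the single stable letter $g_\star^{-1}$, and all $\beta$ empty. Let $B$ be the free group on its horizontal letters. The relations read $g_\star xg_\star^{-1}=\theta(x)$, where the $\theta(x)$ are distinct positive words of a common length $\ell$. By Lemma~\ref{lem:taut}, the $g_j$ generate a quasiconvex copy of $C$ in $G_2$.

Let $G'$ be a transducer group with a new noise alphabet $D'$, no signals, and stable letters $x^{-1}$ for $x\in X_0$. Put $U=F(D')$. Then $P$ is a retract of $G'$, $U\cap P=1$, and $wUw^{-1}\subseteq U$ for all $w\in X_0^*$.

Finally put
\[
G''=G_1*_CG_2,\qquad G=G'*_PG'',\qquad H=\langle U,B\rangle .
\]
By Section~\ref{sec:amalgam}, $G''$ and $G$ are torsion-free hyperbolic, $G_2$ is quasiconvex in $G''$, and $G''$ is quasiconvex in $G$. The edge group $C$ is then quasiconvex in $G''$, and hence so is $G_1$.

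\begin{prop}\label{prop:growth}
We have $H=U*B$, and $H\le G$ has a Cannon--Thurston map. For every infinite computation $\gamma=u_0\star u_1\star\cdots$, the point
\[
p_\gamma=u_0\,\theta(u_1)\,\theta^2(u_2)\cdots\in\partial B
\]
has the same image in $\partial G$ as some point of $\partial U$.
\end{prop}

\begin{proof}
We verify the hypotheses of Proposition~\ref{prop:amalgam}(2). By Section~\ref{sec:trans} and the quasiconvexity just noted, $U\le G'$, $P\le G''$ and $B\le G''$ have Cannon--Thurston maps. Also $B\cap P\subseteq C\cap P=1$.

By Lemma~\ref{lem:sat}, $\Hull_{G''}(P)$ lies near $Y$. So it suffices to show that each $g\in G''$ satisfies $bg\in Y$ for only finitely many $b\in B$. After translating we may assume that $g\in Y$. Then any such $b$ lies in $G_1\cap G_2=C$. Apply both parts of Lemma~\ref{lem:taut} to a taut path in $Y$ from $1$ to $bg$. It follows that the bare path from $1$ to $b$ lies in $Y$, apart from a terminal segment whose length is bounded in terms of $g$. By $(*)$, $b$ is a computation followed by a word of bounded length. The exponent sum of $g_\star$ vanishes on $B$, so this computation contains $\star$ a bounded number of times. Hence there are finitely many such $b$, and the first assertion follows.

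The word $\gamma$ defines a point $\xi\in\partial C\subseteq\partial G$. In $G_2$ we have
\[
u_0\theta(u_1)\cdots\theta^k(u_k)=u_0g_\star u_1\cdots g_\star u_k\,g_\star^{-k},
\]
and the right side is bare. So $p_\gamma$ maps to $\xi$.

Let $\gamma_n$ be the product of the first $n$ letters $g_j$ of $\gamma$, and let $\tau_n$ be the vertex of $\overline Y$ where it ends. Put $w_n=\gamma_n\tau_n\in G_1$. All horizontal letters of $\gamma_n$ are positive and all its vertical letters are negative. So the relation $x\tau^x=\tau\phi(\tau,x)$ shows that the $w_n$ are longer and longer prefixes of an infinite positive word in $X_0$. After free reduction, $\gamma_n\tau_n$ is a bare word beginning with $\gamma_{n-1}$, so $w_n\to\xi$.

Fix $d\in D'$. The words $w_ndw_n^{-1}$ are taut in $G'$, so they have the same limit in $\partial G'$ as the $w_n$. By Proposition~\ref{prop:amalgam}(1) they converge to $\xi$ in $G$. They lie in $U$, so any accumulation point in $\partial U$ maps to $\xi$.
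\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Corollary~\ref{cor:transfer}, embed $H$ quasiconvexly in $F_r$, and $F_r$ in a hyperbolic group, so that the resulting lamination $\Lambda$ contains that of $H\le G$. The leaves from $\partial U$ to the points $p_\gamma$ pass through $1$ in $H$. So there is an integer $K$ such that they pass within $K$ of $1$ in $F_r$, and such that, for large $n$, the first $n$ letters of $p_\gamma$ in $F_r$ determine its first $\lfloor n/K\rfloor$ letters in $H$.

Make the binary choices in $\gamma$ by tossing fair coins, and let $\mu$ be the distribution of $p_\gamma\in\mathcal E_\Lambda$. A choice in $u_j$ selects one of two distinct words of length $\ell^j$ at a fixed position of $p_\gamma$ in $H$. Let $n$ be large, and let $k$ satisfy $N(k-1)<n\le N(k)$. Since $|u_k|\ge n$, the first $n$ letters of $p_\gamma$ in $F_r$ determine at least $\lfloor n/(K\ell^k)\rfloor$ of the first choices. Since $n\ge k!$ and $\psi(n)\ge k!$,
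\[
\Big\lfloor\frac{n}{K\ell^k}\Big\rfloor-\frac n{\psi(n)}\ \ge\ \frac{k!}{K\ell^k}-2\ \longrightarrow\ \infty .
\]
So every cylinder of length $n$ has $\mu$-measure at most $\delta_n2^{-n/\psi(n)}$, where $\delta_n\to0$. In particular, the points $p_\gamma$ have at least $\delta_n^{-1}2^{n/\psi(n)}$ distinct prefixes of length $n$. After its first $K$ letters are deleted, each prefix can be read along a leaf. Hence
\[
p_\Lambda(n)\ge p_\Lambda(n-K)\ge(2r)^{-K}\delta_n^{-1}2^{n/\psi(n)}\ge2^{n/\psi(n)}
\]
for all large $n$.
\end{proof}

\section{Open problems}

The finiteness theorem of~\cite{BHLM} uses a bundle or a tree of spaces in which $H$ is a fiber. In view of Theorem~\ref{thm:A}, it would be useful to have a criterion for finiteness that refers only to the pair $H\le G$.

\begin{prob}
Suppose that the Cannon--Thurston map for $H\le G$ exists. Is it finite-to-one if it is surjective? Is it finite-to-one if the distortion of $H$ is at most exponential?
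\end{prob}

Our proof of Theorem~\ref{thm:B} gives no useful bound on the dimension.

\begin{prob}
Does Theorem~\ref{thm:B} hold with $d=4$?
\end{prob}

The leaves that we count in Theorem~\ref{thm:C} belong to uncountably many different fibers.

\begin{prob}
For $H=F_r$, how fast can the number of cylinders of length $n$ that meet a single fiber grow?
\end{prob}

\begin{thebibliography}{99}

\bibitem{BR13} O. Baker and T. Riley, \emph{Cannon--Thurston maps do not always exist}, Forum Math. Sigma \textbf{1} (2013), e3.

\bibitem{BR20} O. Baker and T. Riley, \emph{Cannon--Thurston maps, subgroup distortion, and hyperbolic hydra}, Groups Geom. Dyn. \textbf{14} (2020), 255--282.

\bibitem{Be} M. Bestvina, \emph{Questions in geometric group theory}, problem list, 2004.

\bibitem{BHLM} I. Bhattacharyya, R. Halder, N. Lazarovich and M. Mj, \emph{Finiteness of Cannon--Thurston fibers}, arXiv:2603.22428.

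\bibitem{BS} J. S. Birman and C. Series, \emph{Geodesics with bounded intersection number on surfaces are sparsely distributed}, Topology \textbf{24} (1985), 217--225.

\bibitem{Bo} B. H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012), 1250016.

\bibitem{BDR} N. Brady, W. Dison and T. Riley, \emph{Hyperbolic hydra}, Groups Geom. Dyn. \textbf{7} (2013), 961--976.

\bibitem{CT} J. W. Cannon and W. P. Thurston, \emph{Group invariant Peano curves}, Geom. Topol. \textbf{11} (2007), 1315--1355.

\bibitem{Da} F. Dahmani, \emph{Combination of convergence groups}, Geom. Topol. \textbf{7} (2003), 933--963.

\bibitem{DH} M. Desgroseilliers and F. Haglund, \emph{On some convex cocompact groups in real hyperbolic space}, Geom. Topol. \textbf{17} (2013), 2431--2484.

\bibitem{DKT} S. Dowdall, I. Kapovich and S. J. Taylor, \emph{Cannon--Thurston maps for hyperbolic free group extensions}, Israel J. Math. \textbf{216} (2016), 753--797.

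\bibitem{Gh} P. Ghosh, \emph{Limits of conjugacy classes under iterates of hyperbolic elements of $\mathrm{Out}(\mathbb F)$}, Groups Geom. Dyn. \textbf{14} (2020), 177--211.

\bibitem{Hr} G. C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. \textbf{10} (2010), 1807--1856.

\bibitem{Ka99} I. Kapovich, \emph{A non-quasiconvexity embedding theorem for hyperbolic groups}, Math. Proc. Cambridge Philos. Soc. \textbf{127} (1999), 461--486.

\bibitem{Ka26} I. Kapovich, \emph{On the Hausdorff dimension and attracting laminations for fully irreducible automorphisms of free groups}, J. Groups Complex. Cryptol. \textbf{18} (2026), no.~1.

\bibitem{KL} I. Kapovich and M. Lustig, \emph{Cannon--Thurston fibers for iwip automorphisms of $F_N$}, J. Lond. Math. Soc. (2) \textbf{91} (2015), 203--224.

\bibitem{MO} Y. Matsuda and S. Oguni, \emph{On Cannon--Thurston maps for relatively hyperbolic groups}, J. Group Theory \textbf{17} (2014), 41--47.

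\bibitem{MW} J. P. McCammond and D. T. Wise, \emph{Fans and ladders in small cancellation theory}, Proc. London Math. Soc. (3) \textbf{84} (2002), 599--644.

\bibitem{Mi} M. L. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem{MiW} Y. N. Minsky and T. Wang, \emph{Ending currents of hyperbolic group actions}, arXiv:2610.18887.

\bibitem{M98a} M. Mitra, \emph{Cannon--Thurston maps for hyperbolic group extensions}, Topology \textbf{37} (1998), 527--538.

\bibitem{M98b} M. Mitra, \emph{Cannon--Thurston maps for trees of hyperbolic metric spaces}, J. Differential Geom. \textbf{48} (1998), 135--164.

\bibitem{Mj17} M. Mj, \emph{Cannon--Thurston maps for Kleinian groups}, Forum Math. Pi \textbf{5} (2017), e1.

\bibitem{Os} D. V. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. \textbf{179} (2006), no.~843.

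\bibitem{Ray} R. Ray, \emph{A real hyperbolic convex cocompact group with a free subgroup without Cannon--Thurston map and another free subgroup with proper conjugation}, arXiv:2612.12693.

\bibitem{Ri} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. \textbf{14} (1982), 45--47.

\bibitem{Wi} D. T. Wise, \emph{Incoherent negatively curved groups}, Proc. Amer. Math. Soc. \textbf{126} (1998), 957--964.

\end{thebibliography}
\end{document}
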